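\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{proofclaim}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\dic}{\vec{\chi}}
\newcommand{\bic}{\overset{\leftrightarrow}{\omega}}
\newcommand{\deltil}{\tilde{\Delta}}
\newcommand{\delmin}{\Delta_{\min}}
\newcommand{\delplus}{\Delta^{+}}
\newcommand{\CC}{\mathcal{C}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\let\leq\leqslant
\let\geq\geqslant

\title{Explicit Reed-type bounds for all digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

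\begin{document}

\begin{abstract}
Reed's conjecture bounds the chromatic number of a graph by the rounded-up average of $\Delta+1$ and $\omega$. Kawarabayashi and Picasarri-Arrieta extended it to digraphs and proved that $\dic(D)\leq\lceil(1-\epsilon)(\deltil(D)+1)+\epsilon\bic(D)\rceil$ for a very small absolute constant $\epsilon>0$. Here $\dic$ is the dichromatic number, $\bic$ is the biclique number, and $\deltil$ is the largest geometric mean of the in- and out-degree of a vertex.

We prove this inequality for every digraph with $\epsilon=(4-\sqrt6)/5>0.31$, the conjectured value being $\frac12$. With the maximum out-degree in place of $\deltil$, and no condition on the in-degrees, we obtain $\epsilon=\frac13$. Both bounds hold in local form and require no lower bound on the degrees. It follows that two further conjectures of the same authors, on the parameter $\delmin(D)=\max_v\min(d^+(v),d^-(v))$, hold with $\epsilon=\frac13$.

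We also show that every oriented graph $D$ satisfies $\dic(D)\leq\lceil\frac23(\delmin(D)+1)\rceil$. The proofs are elementary.
\end{abstract}

\maketitle

\section{Introduction}

The chromatic number of a graph $G$ lies between $\omega(G)$ and $\Delta(G)+1$. Reed~\cite{reed} conjectured in 1998 that it never exceeds the midpoint of this range, rounded up.

\begin{conjecture}[Reed~\cite{reed}]\label{conj:reed}
For $\epsilon=\frac12$ and every graph $G$,
\begin{equation}\label{eq:reed}
\chi(G)\leq\lceil(1-\epsilon)(\Delta(G)+1)+\epsilon\omega(G)\rceil.
\end{equation}
\end{conjecture}

Reed himself established~\eqref{eq:reed} for some $\epsilon>0$. For large maximum degree, Hurley, de Joannis de Verclos, and Kang~\cite{hurley} reached $\epsilon=0.119$. Very recently, Murff and Arsiwalla~\cite{MA} obtained $\epsilon=\frac14$ for all graphs. Their bound has the local form proposed by King~\cite{king}, in which the degree and the clique number are measured at the same vertex.

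This paper concerns the directed version of the problem. A \emph{$k$-dicolouring} of a digraph $D$ is a colouring of its vertices with $k$ colours and no monochromatic directed cycle. The least $k$ for which one exists is the \emph{dichromatic number} $\dic(D)$~\cite{NL}. A \emph{biclique} is a set of vertices any two of which are joined by arcs in both directions. We write $\bic(D)$ for the largest size of a biclique, and $\bic(v)$ for the largest size of a biclique containing the vertex $v$. Finally, let
\[
\deltil(D)=\max_{v}\sqrt{d^+(v)d^-(v)},\qquad \delplus(D)=\max_v d^+(v),
\]
and $\delmin(D)=\max_v\min(d^+(v),d^-(v))$.

Kawarabayashi and Picasarri-Arrieta proposed the following conjecture. It contains Conjecture~\ref{conj:reed}, as well as a conjecture of Harutyunyan and Mohar~\cite{HM} on oriented graphs.

\begin{conjecture}[{\cite[Conj.~1.6]{KP}}]\label{conj:KP}
For every digraph $D$,
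\[
\dic(D)\leq\left\lceil\frac{\deltil(D)+1+\bic(D)}{2}\right\rceil.
\]
\end{conjecture}

Their main theorem is the directed counterpart of Reed's result.

\begin{theorem}[{\cite[Thm.~1.7]{KP}}]\label{thm:KP}
For some absolute constant $\epsilon>0$, the inequality $\dic(D)\leq\lceil(1-\epsilon)(\deltil(D)+1)+\epsilon\bic(D)\rceil$ holds for all digraphs $D$.
\end{theorem}

The proof is probabilistic, and the constant it gives is at most $1/(9000e^7)\approx10^{-7}$. Our main result raises this constant above $0.31$ and makes the bound local.

\begin{theorem}\label{thm:main}
Let $\epsilon=(4-\sqrt6)/5=0.3101\ldots$ For every digraph $D$,
\[
\dic(D)\leq\max_{v\in V(D)}\left\lceil(1-\epsilon)\left(\sqrt{d^+(v)d^-(v)}+1\right)+\epsilon\bic(v)\right\rceil.
\]
In particular, $\dic(D)\leq\lceil(1-\epsilon)(\deltil(D)+1)+\epsilon\bic(D)\rceil$.
\end{theorem}

It is asked in~\cite[Sec.~8]{KP} whether Theorem~\ref{thm:KP} remains true with $\delplus$ in place of $\deltil$. The question is posed there even for oriented graphs, where neither the Local Lemma nor Lov\'asz's partition theorem applies. Harutyunyan, Kawarabayashi, Picasarri-Arrieta, and Puig i Surroca~\cite{HKPP} later proved results of Borodin--Kostochka type for these parameters, which give a $(\Delta-1)$-dicolouring when the relevant degree $\Delta$ is large. We show that one can take $\epsilon=\frac13$ for $\delplus$, and indeed for any fixed weighted average of the two degrees.

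\begin{theorem}\label{thm:out}
For every digraph $D$ and every $\lambda\in[0,1]$,
\[
\dic(D)\leq\max_{v\in V(D)}\left\lceil\tfrac23\big(\lambda d^+(v)+(1-\lambda)d^-(v)+1\big)+\tfrac13\bic(v)\right\rceil.
\]
In particular, $\dic(D)\leq\lceil\frac23(\delplus(D)+1)+\frac13\bic(D)\rceil$.
\end{theorem}

On symmetric digraphs, both theorems give a larger constant than that of~\cite{MA}.

A \emph{directed clique} is the union of two disjoint, possibly empty, bicliques $X_1,X_2$ such that all arcs from $X_1$ to $X_2$ are present. Let $\vec\omega(D)$ be the largest size of a directed clique, so that $\vec\omega(D)\leq2\bic(D)$. Theorem~\ref{thm:out} yields Conjectures~8.1 and~8.2 of~\cite{KP} with $\epsilon=\frac13$.

\begin{corollary}\label{cor:min}
For every digraph $D$,
\[
\dic(D)\leq\left\lceil\tfrac23(\delmin(D)+1)+\tfrac13\vec\omega(D)\right\rceil\leq\left\lceil\tfrac23(\delmin(D)+1)+\tfrac23\bic(D)\right\rceil.
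\]
\end{corollary}

For an oriented graph $D$ with underlying graph $G$, it is shown in~\cite[Thm.~1.5]{KP} that $\dic(D)\leq\frac{\sqrt2}{2}\deltil(D)+2$ and $\dic(D)\leq\frac13\Delta(G)+2$. The first bound improves one of Golowich~\cite{golowich}. Since $\delmin(D)\leq\deltil(D)$ and $\delmin(D)\leq\frac12\Delta(G)$, the next theorem strengthens both. It also implies the inequality $\dic(D)\leq\max(2,\delmin(D))$ of Picasarri-Arrieta~\cite{PA}.

\begin{theorem}\label{thm:oriented}
If $D$ is an oriented graph, then $\dic(D)\leq\lceil\frac23(\delmin(D)+1)\rceil$.
\end{theorem}

All these results follow from one statement, which locates a set of vertices whose in- and out-degrees are both large on average.

\begin{theorem}\label{thm:key}
Let $k\geq1$ be an integer and let $D$ be a digraph with $\dic(D)>k$. For $v\in V(D)$ and $\ast\in\{+,-\}$, put
\[
g^\ast(v)=\max\big(0,\lfloor3k/2\rfloor-d^\ast(v)\big).
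\]
There is a non-empty set $R$ of vertices, each of in- and out-degree at least $k$, such that
\begin{equation}\label{eq:key}
\sum_{v\in R}\frac{2g^\ast(v)-1}{\bic(v)}<|R|\qquad\text{for both }\ast\in\{+,-\}.
\end{equation}
If $D$ is an oriented graph, then moreover $2\sum_{v\in R}g^\ast(v)<|R|$ for both $\ast\in\{+,-\}$.
\end{theorem}

Our proof builds on that of Murff and Arsiwalla~\cite{MA}, which continues the work on extremal vertex partitions of Lov\'asz~\cite{lovasz}, Catlin~\cite{catlin}, Mozhan~\cite{mozhan}, and Rabern~\cite{rabern}. They split the colours into groups and reserve one colour in each group. They minimise first the use of reserved colours and then the number of edges inside the groups. They then move an uncoloured vertex around, recording one colouring for each vertex reached. We follow this scheme, and Lemmas~\ref{lem:exchange}, \ref{lem:transfer}, and~\ref{lem:digon} are directed versions of their exchange, transfer, and lifting arguments. Two ingredients are added.

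The first deals with directions. Counting the arcs inside a group gives no control when a vertex has few out-neighbours there but many in-neighbours. We instead make an ordering of the vertices part of the structure being optimised, and count only the backward arcs. A vertex placed last then pays only for its out-neighbours, and a vertex placed first only for its in-neighbours.

The second deals with groups of two colours, which produce odd cycles as well as cliques. In~\cite{MA} the long odd cycles cost a factor $\frac54$ on the clique number, and the constant $\frac14$ comes from groups of three. We remove this loss by a discharging argument on the tree of recorded colourings.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:moving} describes the recolouring operations, and Section~\ref{sec:bicliques} uses them to find bicliques. The discharging argument, which completes the proof of Theorem~\ref{thm:key}, is in Section~\ref{sec:counting}. The other results are deduced in Section~\ref{sec:main}. We do not reach the value $\epsilon=\frac12$ of Conjecture~\ref{conj:KP}, and Section~\ref{sec:further} explains where the method stops.

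\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Digraphs are finite and have no loops or parallel arcs. A \emph{digon} consists of two opposite arcs $uv$ and $vu$, and an \emph{oriented graph} is a digraph without digons. We write $[k]=\{1,\dots,k\}$, and $|G|$ for the number of vertices of a graph $G$. For a real function $w$ and a set $X$, let $w(X)=\sum_{v\in X}w(v)$. In a rooted tree $T$, the set consisting of a vertex $z$ and all its descendants is denoted by $T_z$.

\subsection{Backedge graphs}
Let $\prec$ be a linear ordering of the vertices of a digraph $D$. The \emph{backedge graph} of $(D,\prec)$ is the undirected graph on $V(D)$ in which two vertices $u\prec v$ are adjacent when $vu$ is an arc. Thus the last vertex is adjacent exactly to its out-neighbours, and the first exactly to its in-neighbours. Moving one vertex in the ordering changes only edges incident with that vertex. The following observation is well known; see for instance~\cite{AACL}.

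\begin{lemma}\label{lem:backedge}
A colouring of $V(D)$ is a dicolouring if and only if it is a proper colouring of the backedge graph of $(D,\prec)$ for some ordering $\prec$.
\end{lemma}
\begin{proof}
Every directed cycle has a backward arc in every ordering, which gives one implication. For the other, concatenate topological orderings of the colour classes.
\end{proof}

\section{Moving an uncoloured vertex}\label{sec:moving}

Throughout Sections~\ref{sec:moving} to~\ref{sec:counting}, we fix $k$, $D$, and $g^\pm$ as in Theorem~\ref{thm:key}, and set $q=\lfloor k/2\rfloor$. Let $F$ be a minimal induced subdigraph of $D$ that is not $k$-dicolourable.

A \emph{state} is a triple $\sigma=(x,\prec,\phi)$, where $x$ is a vertex of $F$ called the \emph{hole}, $\prec$ is an ordering of $V(F-x)$, and $\phi\colon V(F-x)\to[k]$ is a proper colouring of the backedge graph of $(F-x,\prec)$. States exist by the minimality of $F$ and Lemma~\ref{lem:backedge}. As $F$ is not $k$-dicolourable, every state has the following property.
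\begin{equation}\label{eq:blocked}
\parbox{0.84\textwidth}{\itshape Wherever the hole is inserted in the ordering, it has a neighbour of each of the $k$ colours in the resulting backedge graph.}\tag{$\star$}
\end{equation}

For $i\in[q]$, let $P_i(\sigma)$ be the set of vertices coloured $2i-1$ or $2i$, and let $G_i(\sigma)$ be the subgraph of the backedge graph induced by $P_i(\sigma)$. When $k$ is odd, colour $k$ belongs to no pair. Define
\[
c_1(\sigma)=|\{v:\phi(v)\text{ is even}\}|\qquad\text{and}\qquad c_2(\sigma)=\sum_{i=1}^q|E(G_i(\sigma))|.
\]
A state is \emph{optimal} if $(c_1,c_2)$ is lexicographically minimum among all states, over all choices of hole, ordering, and colouring.

A \emph{cell} of $\sigma$ is a component of some $G_i(\sigma)$ that is a path with an even number of vertices. To \emph{flip} a cell is to interchange the colours $2i-1$ and $2i$ on it. This gives another state with the same graphs $G_j$ and the same value of $(c_1,c_2)$.

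An index $i\in[q]$ is \emph{out-tight} in $\sigma$ if the hole has exactly two out-neighbours in $P_i(\sigma)$. We define \emph{in-tight} indices in the same way.

\begin{lemma}\label{lem:tight}
If $x$ is the hole of a state, then $d^+(x)\geq k$ and $d^-(x)\geq k$. Moreover, at least $g^+(x)$ indices are out-tight and at least $g^-(x)$ are in-tight.
\end{lemma}
\begin{proof}
Inserting $x$ last in~\eqref{eq:blocked} shows that $x$ has an out-neighbour of every colour. So if $t$ indices are out-tight, then $d^+(x)\geq k+(q-t)$, and $k+q=\lfloor3k/2\rfloor$. For in-neighbours, insert $x$ first.
\end{proof}

In an optimal state, a tight index lets the hole move.

\begin{lemma}\label{lem:exchange}
Let $\sigma=(x,\prec,\phi)$ be an optimal state in which $i$ is out-tight (respectively in-tight). Extend $\prec$ to an ordering $\prec'$ by inserting $x$ last (respectively first). Let $J$ be the subgraph of the backedge graph of $(F,\prec')$ induced by $P_i(\sigma)\cup\{x\}$, and let $W$ be the component of $J$ containing $x$.

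Then $W$ is an odd cycle. Moreover, for every $z\in V(W)$ there is an optimal state $\tau$ with hole $z$ such that
\begin{equation}\label{eq:exchange}
G_i(\tau)=J-z\qquad\text{and}\qquad G_j(\tau)=G_j(\sigma)\text{ for all }j\neq i.
\end{equation}
\end{lemma}
\begin{proof}
Call $z\in V(J)$ \emph{available} if it is the hole of an optimal state $\tau$ that satisfies~\eqref{eq:exchange} and whose ordering is the restriction of $\prec'$. The vertex $x$ is available, and $d_J(x)=2$.

Let $z$ be available, with corresponding state $\tau$. From $c_2(\tau)=c_2(\sigma)$ we get $d_J(z)=d_J(x)=2$. By~\eqref{eq:blocked}, the two neighbours of $z$ in $J$ are coloured $2i-1$ and $2i$. Let $z'$ be either of them. Give $z$ the colour of $z'$ and uncolour $z'$, again ordering the vertices by $\prec'$. This is a state $\tau'$, because $z'$ was the only neighbour of $z$ with that colour. It satisfies
\[
c_1(\tau')=c_1(\tau)\qquad\text{and}\qquad c_2(\tau')=c_2(\tau)+2-d_J(z').
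\]
Applying~\eqref{eq:blocked} to $\tau'$ gives $d_J(z')\geq2$. Hence $\tau'$ is optimal and $z'$ is available.

It follows that every vertex of $W$ is available and has degree $2$, so $W$ is a cycle. The path $W-x$ is properly $2$-coloured by $\phi$ and its ends have different colours. Thus $W$ is odd.
\end{proof}

In the setting of Lemma~\ref{lem:exchange}, the path $W-x$ is a cell of $\sigma$. We call it an \emph{out-target} (respectively \emph{in-target}) of $\sigma$, and use \emph{target} for either kind. The out-neighbours (respectively in-neighbours) of $x$ in $P_i(\sigma)$ are exactly the two ends of this path. We say that $\tau$ is obtained from $\sigma$ by \emph{exchanging $x$ with $z$}. An exchange replaces the cell $W-x$ by the cell $W-z$, and leaves all other components of $G_1,\dots,G_q$ unchanged.

The next lemma says that, for our purposes, any vertex of a cell can be treated as a hole.

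\begin{lemma}\label{lem:transfer}
Let $\tau$ be an optimal state, let $i\in[q]$, and let $y$ be the hole of $\tau$ or a vertex of one of its cells. Then the following cannot all hold:
\begin{enumerate}[(i)]
\item every out-neighbour of $y$ in $P_i(\tau)$ lies in a cell;
\item no cell of $G_i(\tau)$ contains two out-neighbours of $y$;
\item no cell of $G_i(\tau)$ contains both $y$ and an out-neighbour of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that they do. We can then flip cells so that all out-neighbours of $y$ in $P_i(\tau)$ have colour $2i$ and so that $y$, unless it is the hole, has an even colour. Now place $y$ last in the ordering and give it colour $2i-1$. The colouring of the backedge graph is proper. If $y$ was the hole, this contradicts~\eqref{eq:blocked}. Otherwise we have obtained a state with a smaller value of $c_1$.
\end{proof}

\section{Finding bicliques}\label{sec:bicliques}

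Fix an optimal state $\sigma_r$ with hole $r$. We construct a set $R\subseteq V(F)$, a tree $T$ on $R$ rooted at $r$, an optimal state $\sigma_y$ with hole $y$ for each $y\in R$, and a family $\CC$ of cells of $\sigma_r$. At the start, $R=\{r\}$ and $\CC$ is empty. We maintain three properties, the first of which is the following.
\begin{enumerate}[(a)]
\item\label{p:tree} The vertex sets of the cells in $\CC$ partition $R\setminus\{r\}$. The vertices of each $C\in\CC$ have a common parent $b_C$ in $T$, and $C$ comes with an odd cycle $W_C$ through $b_C$ such that $C=W_C-b_C$.
\end{enumerate}
For $C\in\CC$ and $y\in R$, put
\[
p_C(y)=\begin{cases}z&\text{if $y\in T_z$ for some $z\in V(C)$,}\\ b_C&\text{otherwise,}\end{cases}
\qquad\text{and}\qquad C^y=W_C-p_C(y).
\]
The other two properties hold for every $y\in R$.
\begin{enumerate}[(a),start=2]
\item\label{p:replace} For each $i\in[q]$, the graph $G_i(\sigma_y)$ is obtained from $G_i(\sigma_r)$ by replacing each of its components $C\in\CC$ by the path $C^y$.
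\item\label{p:cover} The vertex sets of the paths $C^y$, for $C\in\CC$, partition $R\setminus\{y\}$.
\end{enumerate}

Suppose that, for some $y\in R$, the state $\sigma_y$ has a target that is not one of the paths in~\ref{p:cover}. By~\ref{p:replace}, this target is a cell $C$ of $\sigma_r$ that is not in $\CC$, so it is disjoint from $R$. Add $C$ to $\CC$, set $b_C=y$, and let $W_C$ be the cycle given by Lemma~\ref{lem:exchange}. Add each $z\in V(C)$ to $R$ as a child of $y$, and let $\sigma_z$ be obtained from $\sigma_y$ by exchanging $y$ with $z$.

This step preserves~\ref{p:tree}--\ref{p:cover}. Indeed, $C$ is a component in every previously recorded state $\sigma_u$, and $p_C(u)=b_C$. For a new vertex $z$, we have $p_C(z)=z$ and $p_{C'}(z)=p_{C'}(y)$ for every earlier cell $C'$. This agrees with the effect of the exchange, which only replaces $C$ by $W_C-z$.

We repeat the step as long as possible, and from now on $R$, $T$, and $\CC$ denote the final objects. Every target of every $\sigma_y$ is then $C^y$ for some $C\in\CC$. For $C\in\CC$, define
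\[
L_C=\{y\in R:C^y\text{ is an out-target of }\sigma_y\}.
\]
Distinct out-tight indices give distinct targets. So Lemma~\ref{lem:tight} implies
\begin{equation}\label{eq:rows}
|\{C\in\CC:y\in L_C\}|\geq g^+(y)\qquad\text{for every }y\in R.
\end{equation}

\begin{lemma}\label{lem:digon}
Let $C\in\CC$ and let $y,y'\in L_C$ be distinct. If $p_C(y)$ and $p_C(y')$ are equal or adjacent on $W_C$, then $y$ and $y'$ are joined by a digon.
\end{lemma}
\begin{proof}
By symmetry, it is enough to show that $y'y$ is an arc. Suppose that it is not. Write $W=W_C$, $z=p_C(y)$, and $z'=p_C(y')$, and let $i$ be the index for which $C$ is a component of $G_i(\sigma_r)$. Since $y'\in L_C$,
\begin{equation}\label{eq:private}
\text{the out-neighbours of $y'$ in $P_i(\sigma_{y'})$ are the two neighbours of $z'$ on $W$.}
\end{equation}
Let $N$ consist of $z'$ and its two neighbours on $W$. As $W-z'$ is a cell of $\sigma_{y'}$, all out-neighbours of $y'$ in $W$ belong to $N$. By assumption $z\in N$. Choose $v\in N\setminus\{z\}$, taking $v=z'$ if $z'\neq z$.

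The path $W-z$ is an out-target of $\sigma_y$ and contains $v$. Let $\tau$ be the optimal state obtained from $\sigma_y$ by exchanging $y$ with $v$. Its new cell $C^\ast$ has vertex set $(V(W)\setminus\{z,v\})\cup\{y\}$. Since $|N\setminus\{z,v\}|=1$ and $y'y$ is not an arc, $y'$ has at most one out-neighbour in $C^\ast$.

We next locate $y'$ in $\tau$. It is the hole of $\sigma_{y'}$, so it does not lie on $W-z'$. Hence, if $y'$ lies on $W-z$, then $y'=z'=v$ is the hole of $\tau$. Otherwise, by~\ref{p:cover}, $y'$ lies in a cell $B^y$ with $B\in\CC\setminus\{C\}$, which is also a cell of $\tau$. In both cases $y'\notin V(C^\ast)$.

Now consider a component of $G_i(\tau)$ other than $C^\ast$. By~\ref{p:replace}, there are two possibilities.
\begin{itemize}
\item It is a component of $G_i(\sigma_r)$ that is not in $\CC$. Then it is also a component of $G_i(\sigma_{y'})$, and by~\eqref{eq:private} it contains no out-neighbour of $y'$.
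\item It is a cell $B^y$ with $B\in\CC\setminus\{C\}$. All its vertices, except possibly $p_B(y')$, belong to $B^{y'}$. The latter path contains neither $y'$ nor, by~\eqref{eq:private}, an out-neighbour of $y'$. So $B^y$ contains at most one out-neighbour of $y'$, and none if it contains $y'$.
\end{itemize}
Thus $\tau$, $i$, and $y'$ satisfy all three conditions of Lemma~\ref{lem:transfer}, a contradiction.
\end{proof}

\section{Discharging on the tree}\label{sec:counting}

By Lemma~\ref{lem:digon}, the set $L_C$ is a biclique when $W_C$ is a triangle. When $W_C$ is longer, $L_C$ may be too large for a direct double count. We show that this forces $T$ to branch at $C$, and that the branches can pay for the excess.

\begin{lemma}\label{lem:discharging}
Let $w$ be a non-negative function on $R$ such that $w(Q)\leq1$ for every biclique $Q\subseteq R$. Then
\[
2\sum_{C\in\CC}w(L_C)\leq|R|-1+w(R).
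\]
\end{lemma}
\begin{proof}
For $C\in\CC$, put $m(C)=w(L_C)-|C|/2$, and call $C$ \emph{heavy} if $m(C)>0$. By~\ref{p:tree}, we have $\sum_{C\in\CC}|C|=|R|-1$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{C\text{ heavy}}2m(C)\leq w(R).
\end{equation}
For $z\in V(W_C)$, let $L_{C,z}=\{y\in L_C:p_C(y)=z\}$. These sets partition $L_C$, and $L_{C,z}\subseteq T_z$ whenever $z\in V(C)$. By Lemma~\ref{lem:digon},
\begin{equation}\label{eq:edge}
w(L_{C,z})+w(L_{C,z'})\leq1\qquad\text{for every edge $zz'$ of $W_C$.}
\end{equation}

\begin{claim}\label{cl:heavy}
If $C$ is heavy, then $|C|\geq4$, $m(C)\leq\frac12$, and $m(C)\leq w(L_{C,z})\leq1-m(C)$ for every $z\in V(W_C)$.
\end{claim}
\begin{proofclaim}
If $|C|=2$, then $L_C$ is a biclique and $m(C)\leq0$. So $|C|\geq4$. For $z\in V(W_C)$, the path $W_C-z$ has a perfect matching with $|C|/2$ edges. Summing~\eqref{eq:edge} over this matching gives $w(L_C)\leq|C|/2+w(L_{C,z})$, that is, $w(L_{C,z})\geq m(C)$. Applying this to a neighbour of $z$ and using~\eqref{eq:edge} gives $w(L_{C,z})\leq1-m(C)$. The two bounds together imply $m(C)\leq\frac12$.
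\end{proofclaim}

The \emph{branches} of a heavy cell $C$ are the sets $T_z$ with $z\in V(C)$. A branch is \emph{occupied} if it contains $b_B$ for some heavy cell $B$, and \emph{free} otherwise. Let $n(C)$ be the number of occupied branches of $C$, and let $f(C)$ be the total weight of its free branches.

\begin{claim}\label{cl:local}
Every heavy cell $C$ satisfies $2m(C)\leq f(C)+n(C)-1$.
\end{claim}
\begin{proofclaim}
We use Claim~\ref{cl:heavy} throughout. If $n(C)\geq2$, the inequality follows from $2m(C)\leq1$. If $n(C)=1$, then $C$ has at least three free branches, each of weight at least $m(C)$, so $f(C)\geq3m(C)$. If $n(C)=0$, then the free branches cover $L_C\setminus L_{C,b_C}$, and
\[
f(C)\geq w(L_C)-w(L_{C,b_C})\geq\big(2+m(C)\big)-\big(1-m(C)\big)=1+2m(C).\qedhere
\]
\end{proofclaim}

\begin{claim}\label{cl:global}
We have $\sum_{C\text{ heavy}}f(C)\leq w(R)$ and $\sum_{C\text{ heavy}}(n(C)-1)\leq0$.
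\end{claim}
\begin{proofclaim}
Suppose that two distinct branches $T_z$ and $T_{z'}$ of heavy cells intersect. We may assume that $z'$ is a proper descendant of $z$. Then $T_z$ contains the parent of $z'$, which is $b_{B'}$ for the heavy cell $B'$ containing $z'$. In particular $T_z$ is occupied. Hence the free branches are pairwise disjoint, which gives the first inequality.

To each occupied branch $T_z$, assign a heavy cell $B$ with $b_B\in T_z$ and with $b_B$ as close to $z$ as possible. If $T_z$ and $T_{z'}$ as above were assigned the same cell $B$, then $b_B\in T_{z'}$, and $b_{B'}$ would be closer to $z$ than $b_B$ is. The assignment is therefore injective, which gives the second inequality.
\end{proofclaim}

Summing Claim~\ref{cl:local} over the heavy cells and applying Claim~\ref{cl:global} proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Take the set $R$ constructed in Section~\ref{sec:bicliques}. Each of its vertices is the hole of a state, so has in- and out-degree at least $k$ by Lemma~\ref{lem:tight}.

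Reversing all arcs and all orderings preserves every backedge graph and interchanges out-targets with in-targets. The construction of $R$ treats the two kinds of target alike. It is therefore enough to prove the inequalities for $\ast=+$; those for $\ast=-$ follow for the same set $R$.

Let $w(v)=1/\bic(v)$. Every vertex $v$ of a biclique $Q$ has $\bic(v)\geq|Q|$, so $w(Q)\leq1$. By~\eqref{eq:rows} and Lemma~\ref{lem:discharging},
\[
2\sum_{v\in R}g^+(v)w(v)\leq2\sum_{C\in\CC}w(L_C)\leq|R|-1+w(R),
\]
and~\eqref{eq:key} follows.

If $D$ is an oriented graph, then Lemma~\ref{lem:digon} shows that $p_C$ maps $L_C$ injectively to an independent set of the odd cycle $W_C$. Thus $|L_C|\leq|C|/2$, and~\eqref{eq:rows} gives $2\sum_{v\in R}g^+(v)\leq\sum_{C\in\CC}|C|=|R|-1$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

In the proofs of the three theorems, $k\geq1$ denotes the claimed upper bound on $\dic(D)$. We suppose for a contradiction that $\dic(D)>k$, and take $R$ and $g^\pm$ from Theorem~\ref{thm:key}. We write $K=\lfloor3k/2\rfloor$, so that $2K\geq3k-1$.

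\begin{proof}[Proof of Theorem~\ref{thm:main}]
The constant $\epsilon=(4-\sqrt6)/5$ satisfies $\epsilon+(1-\epsilon)\sqrt6=2$ and $\epsilon<\frac13$. Define
\[
\psi(a,b)=\epsilon(2K-a-b-1)+(1-\epsilon)\big(\sqrt{ab}+1\big).
\]

\begin{claim}\label{cl:psi}
We have $\psi(a,b)\geq k$ for all $a,b\in[k,K]$.
\end{claim}
\begin{proofclaim}
The function $\psi$ is concave and symmetric, so it suffices to check three corners of the square. First,
\begin{align*}
\psi(k,k)&\geq\epsilon(k-2)+(1-\epsilon)(k+1)=k+1-3\epsilon\geq k,\\
\psi(K,K)&\geq(1-\epsilon)\frac{3k+1}{2}-\epsilon\geq k.
\end{align*}
For $k\geq1$ we have $kK\geq\frac32k^2-\frac12k\geq\big(\frac{\sqrt6}{2}k-\frac14\big)^2$. Hence
\[
\psi(k,K)\geq\epsilon\,\frac{k-3}{2}+(1-\epsilon)\left(\frac{\sqrt6}{2}k+\frac34\right)=k+\frac{3-9\epsilon}{4}\geq k.\qedhere
\]
\end{proofclaim}

Let $v\in R$, and put $a=\min(d^+(v),K)$ and $b=\min(d^-(v),K)$. Then $a,b\in[k,K]$ and $g^+(v)+g^-(v)=2K-a-b$. By Claim~\ref{cl:psi} and the definition of $k$,
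\begin{align*}
\epsilon\big(g^+(v)+g^-(v)-1\big)&=\psi(a,b)-(1-\epsilon)\big(\sqrt{ab}+1\big)\\
&\geq k-(1-\epsilon)\left(\sqrt{d^+(v)d^-(v)}+1\right)\geq\epsilon\bic(v).
\end{align*}
So $g^+(v)+g^-(v)-1\geq\bic(v)$ for every $v\in R$. This contradicts the average of the two inequalities~\eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
Let $v\in R$ and $d=\lambda d^+(v)+(1-\lambda)d^-(v)$. By the definition of $k$, we have $3k\geq2d+2+\bic(v)$. Therefore
\[
\lambda\big(2g^+(v)-1\big)+(1-\lambda)\big(2g^-(v)-1\big)\geq2K-2d-1\geq3k-2d-2\geq\bic(v).
\]
This contradicts the combination of the inequalities~\eqref{eq:key} with coefficients $\lambda$ and $1-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oriented}]
Here $K\geq\delmin(D)+1$, so $g^+(v)+g^-(v)\geq1$ for every vertex $v$. Adding the two inequalities that Theorem~\ref{thm:key} gives for oriented graphs yields $2|R|<2|R|$.
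\end{proof}

The corollary follows from a reduction due to Picasarri-Arrieta~\cite{PA}, in the form of~\cite[Prop.~8.3]{KP}. We include the short argument.

\begin{proof}[Proof of Corollary~\ref{cor:min}]
Let $X=\{v:d^+(v)\leq d^-(v)\}$ and $Y=V(D)\setminus X$. Define a digraph $H$ on $V(D)$ consisting of the arcs of $D[X]$, the reversed arcs of $D[Y]$, and a digon for each arc of $D$ from $X$ to $Y$.

Each vertex $v$ has out-degree $\min(d^+(v),d^-(v))$ in $H$, so $\delplus(H)=\delmin(D)$. Each biclique of $H$ is a directed clique of $D$, so $\bic(H)\leq\vec\omega(D)$. A directed cycle of $D$ either lies within $X$ or within $Y$, or uses an arc from $X$ to $Y$. In each case its vertex set contains a directed cycle of $H$. Hence $\dic(D)\leq\dic(H)$, and we apply Theorem~\ref{thm:out} to $H$.
\end{proof}

\section{Further research}\label{sec:further}

Conjecture~\ref{conj:KP} is not settled here, and our argument has a definite limit at $\epsilon=\frac13$. A hole whose in- and out-degree are both at least $3k/2$ may have three in-neighbours and three out-neighbours in every pair of colours. It then has no tight index, and Lemma~\ref{lem:exchange} does not apply. To go further by this route, one would have to move the hole through a pair of colours in which it has three neighbours, while keeping enough freedom to flip colours for Lemma~\ref{lem:transfer}. The first case of the conjecture of Harutyunyan and Mohar that Theorem~\ref{thm:oriented} does not cover is a natural test.

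\begin{problem}
Is every oriented graph with $\deltil\leq4$ $3$-dicolourable?
\end{problem}

The gap between the constants in Theorems~\ref{thm:main} and~\ref{thm:out} has a different source. It comes from vertices whose two degrees are unbalanced, and the extreme case is that of degrees close to $k$ and $3k/2$, the corner $(k,K)$ in Claim~\ref{cl:psi}. Our count treats out-targets and in-targets separately, and it does not use the arcs between the two families of bicliques that they produce.

\begin{problem}
Prove Theorem~\ref{thm:main} with $\epsilon=\frac13$.
\end{problem}

\end{document}
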